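\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title[A dimension-free comparison for harmonic functions]{A dimension-free comparison for harmonic functions with polynomial growth under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\begin{abstract}
Let $(M^n,g)$ be a complete manifold with nonnegative Ricci curvature, and let $h_k(M)$ be the dimension of the space of harmonic functions of growth order at most $k$. The inequality $h_k(M)\le h_k(\R^n)$ proposed by Yau is known to fail. We prove that for every real $k$ it holds up to a factor independent of the dimension: $h_k(M)\le C(k)\,h_k(\R^n)$. No assumption is made on the volume growth or on the tangent cones at infinity. When $k$ lies at distance $\delta$ below an integer, our constant is of order $1/\delta$ up to logarithms, and Ricci-flat examples show that the order $1/\delta$ is necessary. As a corollary, Yau's inequality at an integer $\ell$ holds with constant one once the growth order on $M$ is lowered by $C(\ell)n^{-1}\log^{\ell}n$. We also prove the corresponding comparison between the eigenvalues of a closed manifold with $\Ric\ge n-1$ and those of the round sphere.
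\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete connected Riemannian manifold with $n\ge2$ and nonnegative Ricci curvature. We write $\mu$ for its volume measure and $\rho$ for the distance to a fixed point $p$. For a real number $k\ge0$, let
$$\mathcal H_k(M)=\{u\in C^\infty(M)\mid \Delta u=0,\ \sup (1+\rho)^{-k}|u|<\infty\},\qquad h_k(M)=\dim\mathcal H_k(M).$$

On $\R^n$ the elements of $\mathcal H_k$ are polynomials, so $h_k(\R^n)$ depends only on the integer part $j=\lfloor k\rfloor$. For $j\ge1$ it equals $\binom{n+j-1}{j}+\binom{n+j-2}{j-1}$. In particular, for all $k\ge0$,
\begin{align}\label{eucl}
\frac{n^{j}}{j!}\le h_k(\R^n)\le 2n^{j}.
\end{align}

Yau \cite{Y92} asked whether $h_k(M)$ is finite, and whether
\begin{align}\label{yau}
h_k(M)\le h_k(\R^n).
\end{align}
Finiteness was proved by Colding and Minicozzi \cite{CM97}. Soon afterwards the right order in $k$ was found.

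\begin{thm}[see \cite{CM98}, \cite{L97}]\label{thm-CML}
If $(M^n,g)$ has nonnegative Ricci curvature, then $h_k(M)\le C(n)k^{n-1}$ for $k\ge1$. Equivalently, the ratio $h_k(M)/h_k(\R^n)$ is bounded by a constant depending only on $n$.
\end{thm}

Inequality (\ref{yau}) holds for $k<1$ (Cheng and Yau \cite{CY75}), and for $k=1$ or $n=2$ (Li and Tam \cite{LT89}, \cite{LT91}). Donnelly \cite{Don01} found a counterexample with $1<k<2$. Counterexamples with integer $k$ were recently given in \cite{O1}, \cite{O2}.

On a cone, the growth orders of harmonic functions are determined by the spectrum of the cross-section. Write $0=\lambda_0(X)<\lambda_1(X)\le\cdots$ for the eigenvalues of a compact space $X$, and $N_X(\lambda)$ for the number of those not exceeding $\lambda$. Huang \cite{H21} proved that $h_k(M)\le N_X(k(k+n-2))$, with equality outside a discrete set of $k$, if $M$ has maximal volume growth and a unique tangent cone $C(X)$ at infinity. In this way (\ref{yau}) is tied to the question, recorded in \cite{CM98}, whether
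\begin{align}\label{cm}
\lambda_i(X)\ge\lambda_i(S^n)\quad\text{for all }i
\end{align}
on a closed manifold $X^n$ with $\Ric\ge n-1$. Lin, Wang and Xu \cite{LWX} proved (\ref{cm}) for two-spheres, and Aryan, Han and Zhu \cite{AHZ} proved it for convex hypersurfaces of spheres. It is false in every dimension $n\ge3$, see \cite{A26}, \cite{LWX}.

So one would like to know how much of the Euclidean comparison survives. Theorem \ref{thm-CML} answers this for fixed $n$ and large $k$. We consider the other direction.

\begin{prob}\label{prob}
For fixed $k$, is $h_k(M^n)/h_k(\R^n)$ bounded independently of $M$ and $n$?
\end{prob}

On a cone, the heat trace comparison of B\'erard and Gallot \cite{BG84} gives $h_k\le C(k)n^k$, while Problem \ref{prob} asks for $n^{\lfloor k\rfloor}$. The question is therefore whether a lower Ricci bound can detect that Euclidean growth orders are integers. On $\R^n$ one sees this by differentiating $u$ repeatedly. Under a lower Ricci bound that argument stops after one derivative, because the next commutator involves the full curvature tensor.

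We now state our results, which answer Problem \ref{prob} affirmatively. To each $k\ge0$ we attach the quantities
\begin{align}\label{param}
\ell=\lfloor k\rfloor+1,\qquad \delta=\ell-k\in(0,1],\qquad A=\min\{n,1/\delta\},
\end{align}
and
$$\Phi(n,k)=n^{\ell-1}A\log^{\ell}(2A).$$
Positive constants depending only on $\ell$ are denoted by $C(\ell)$ or $c(\ell)$, and may change from line to line.

\begin{thm}\label{main-1}
Suppose $(M^n,g)$ is complete and has nonnegative Ricci curvature. Then $h_k(M)\le C(\ell)\Phi(n,k)$ for every real $k\ge0$. Equivalently,
\begin{align}\label{main-ineq}
h_k(M)\le C(\ell)\,A\log^{\ell}(2A)\;h_k(\R^n).
\end{align}
In particular $h_k(M)\le C(k)\,h_k(\R^n)$, where $C(k)=C(\ell)\delta^{-1}\log^\ell(2/\delta)$ does not depend on $n$.
\end{thm}

For example, there are at most $Cn$ independent harmonic functions of growth order $1.99$ and at most $Cn^2$ of growth order $2.99$, with an absolute constant $C$. Apart from the logarithm, (\ref{main-ineq}) is optimal in $n$ and $\delta$ simultaneously.

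\begin{thm}\label{main-2}
For every $n\ge2$ and every real $k\ge1$ there is a complete Ricci-flat manifold $M^n$ with $h_k(M)\ge c(\ell)\,A\,h_k(\R^n)$.
\end{thm}

Since the dependence on $\delta$ in (\ref{main-ineq}) is nearly linear, the constant can be traded for a very small change in the growth order.

\begin{cor}\label{cor-shift}
Suppose $(M^n,g)$ is complete and has nonnegative Ricci curvature, and let $\ell$ be a positive integer. Then
$$h_k(M)\le h_\ell(\R^n)\qquad\text{whenever}\quad 0\le k\le\ell-C(\ell)\frac{\log^{\ell}n}{n}.$$
\end{cor}

Theorem \ref{main-1} follows from an inequality in which harmonicity plays no role. Let $H(x,y,t)$ be the heat kernel of $\partial_t-\Delta$.

\begin{thm}\label{main-3}
Suppose $(M^n,g)$ is complete, possibly compact, with $\Ric\ge K\ge0$. For $p\in M$ and $T>0$ put
$$d\nu_T=H(p,\cdot,T)\,d\mu,\qquad c_T=\int_0^T2e^{-2Kt}\,dt.$$
If smooth functions $u_1,\dots,u_m$ are orthonormal in $L^2(\nu_T)$ and
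\begin{align}\label{hyp}
\frac{c_T}{m}\sum_{a=1}^m\int|\nabla u_a|^2\,d\nu_T\le k,
\end{align}
then $m\le C(\ell)\Phi(n,k)$.
\end{thm}

The number $c_T$ is the constant in the usual Poincar\'e inequality for $\nu_T$ (see \cite{BGL}). That inequality says that only one function, the constant, has normalized energy below $1$. Theorem \ref{main-3} is its counterpart at every integer level $\ell$. Letting $T\to\infty$, we obtain a version of Lichnerowicz's estimate for higher eigenvalues.

\begin{cor}\label{cor-eig}
Suppose $X^n$ is a closed connected manifold with $\Ric\ge K>0$.
\begin{description}
\item[(1)] $N_X(kK)\le C(\ell)\Phi(n,k)$ for every $k\ge0$.
\item[(2)] If $K=n-1$ and $\lambda_i(S^n)=\ell(\ell+n-1)$ for an integer $\ell\ge1$, then
\begin{align}\label{eig}
\lambda_i(X)\ge\lambda_i(S^n)-C(\ell)\,\frac{n^{\ell}}{i}\,\log^{\ell}n.
\end{align}
\end{description}
\end{cor}

\begin{rem}
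Fix $\ell$ and let $n$ be large. The eigenvalue $\ell(\ell+n-1)$ of $S^n$ occupies about $n^\ell/\ell!$ indices. For all but a fraction $\epsilon$ of them, (\ref{eig}) gives (\ref{cm}) up to an error $C(\ell)\epsilon^{-1}\log^\ell n$, while the eigenvalues themselves have size $\ell n$. The heat trace comparison gives an error of order $n/\log n$ here. An error of order one is unavoidable: on $\mathbb{CP}^{n/2}$ with $\Ric=n-1$ and $n\geq4$, we have $\lambda_i=\lambda_i(S^n)-4$ for $n+2\le i\le n(n+4)/4$.
\end{rem}

\begin{rem}
Let $X^n\to S^N$ be a linearly full minimal immersion of a closed manifold. Its coordinates are eigenfunctions with eigenvalue $n$. Hence $\Ric_X\ge n/k$ implies $N\le C(k)n^{\lfloor k\rfloor}$, by Corollary \ref{cor-eig}. In particular, the codimension is $O(n)$ when $\Ric_X\ge(\frac12+\epsilon)n$ with $\epsilon>0$ fixed. The first standard immersion of $\mathbb{CP}^{n/2}$ has $\Ric=n/2$ and codimension of order $n^2$.
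\end{rem}

Here is the idea of the proof of Theorem \ref{main-3}. We run the heat flow on the matrix-valued function $(u_au_b)$. At time $0$ this matrix has one nonzero eigenvalue, of mean $m$. At the point $p$ and time $T$ it is the identity. In between, the trace is passed from large eigenvalues to smaller ones. The gradient estimate for the heat flow bounds the average number of such transfers by the left side of (\ref{hyp}). The Li--Yau inequality shows that one transfer rarely lowers an eigenvalue by a factor much larger than $n$. If $m$ is much larger than $n^{\ell-1}$, almost all of the trace must therefore be transferred at least $\ell$ times, and this is where integers enter. Proposition \ref{prop-key} expresses this count as a differential inequality.

\begin{rem}
Interpolation along the heat flow is the method of Bakry, \'Emery and Ledoux \cite{BGL}. Matrix-valued Poincar\'e and entropy inequalities appear in \cite{CT14}, \cite{HT21}, \cite{LJL}. Lemma \ref{lem-bures} is a form of the monotonicity of the Bures, or quantum Fisher, information \cite{BC94}. The Gram determinant argument which leads to Theorem \ref{main-1} goes back to \cite{CM97}, \cite{L97}. Our contribution is the trace functional of Section \ref{sec-3}, whose derivative is a staircase, and the use of the Li--Yau inequality to control the transfers which skip a step.
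\end{rem}

\begin{rem}
We do not settle the exact inequalities (\ref{yau}) and (\ref{cm}) under the corresponding sectional curvature bounds, which are posed as problems in \cite{H21}. We also do not know whether the logarithm in (\ref{main-ineq}) can be removed.
\end{rem}

\section{Preliminaries and notations}\label{sec-2}

Let $M^n$ be complete with $\Ric\ge K\ge0$, and write $P_tf(x)=\int f(y)H(x,y,t)\,d\mu(y)$. The kernel $H$ is smooth, positive and symmetric in $x,y$, and $P_t1=1$. We use the following two results.

\begin{thm}[Li--Yau \cite{LY86}]\label{thm-LY}
For $t>0$,
\begin{align}\label{LY}
\frac{|\nabla H|^2}{H}\le\partial_tH+\frac n{2t}H,
\end{align}
where the gradient may be taken in either space variable. Moreover,
\begin{align}\label{gauss}
H(x,y,t)\le\frac{C(n)}{\mu(B_{\sqrt t}(x))}\,e^{-d(x,y)^2/5t}.
\end{align}
\end{thm}

Gaussian bounds of the same type hold for $\sqrt t\,|\nabla H|$ and $t|\partial_tH|$. By (\ref{gauss}) and volume comparison, for every $q\ge0$,
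\begin{align}\label{moment}
\int d(x,y)^{2q}H(x,y,t)\,d\mu(y)\le C(n,q)\,t^q.
\end{align}
These bounds are used only qualitatively, and their constants do not enter our estimates.

\begin{thm}[see \cite{B87}]\label{thm-dom}
For $t>0$ there are linear maps $Q_t(x,y):T_yM\to T_xM$, smooth in $x,y$ and of operator norm at most $e^{-Kt}$, such that for all $f\in C_c^\infty(M)$,
\begin{align}\label{dom}
\nabla P_tf(x)=\int Q_t(x,y)\nabla f(y)\,H(x,y,t)\,d\mu(y).
\end{align}
\end{thm}

This is the kernel form of the relations $dP_t=\vec P_td$ and $|\vec P_t\omega|\le e^{-Kt}P_t|\omega|$, where $\vec P_t$ is the heat semigroup on one-forms. The kernel of $\vec P_t$ is $Q_tH$, and the bound on $Q_t$ follows by letting $\omega$ concentrate at a point.

We also need the derivatives of a trace function. For $\varphi\in C^2(\R)$ set
$$D_\varphi(s,r)=\frac{\varphi'(s)-\varphi'(r)}{s-r},\qquad D_\varphi(s,s)=\varphi''(s).$$
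The function $\Gamma\mapsto\tr\varphi(\Gamma)$ on symmetric matrices is $C^2$. At $\Gamma=\mathrm{diag}(\gamma_1,\dots,\gamma_m)$, its first and second derivatives in a direction $B$ are
\begin{align}\label{hess}
\sum_a\varphi'(\gamma_a)B_{aa}\qquad\text{and}\qquad\sum_{a,b}D_\varphi(\gamma_a,\gamma_b)B_{ab}^2.
\end{align}
For monomials this is a direct computation. The general case follows by approximating $\varphi$ by polynomials in $C^2$ on compact intervals.

\section{Gram matrices along the heat flow}\label{sec-3}

In this section $M^n$ is complete with $\Ric\ge K\ge0$, and $u=(u_1,\dots,u_m)$ consists of linearly independent functions in $C_c^\infty(M)$. Define
$$\Gamma_{ab}(x,t)=P_t(u_au_b)(x),\qquad E_a(x,t)=P_t|\nabla u_a|^2(x),\qquad E=\sum_aE_a.$$
The matrix $\Gamma$ solves the heat equation and is positive definite for $t>0$. Replacing $u$ by $Ou$, where $O$ is a constant orthogonal matrix, conjugates $\Gamma$ and leaves $E$ unchanged. So, when computing at a given $(x,t)$ with $t>0$, we assume that
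$$\Gamma(x,t)=\mathrm{diag}(\gamma_1,\dots,\gamma_m).$$
The next two lemmas are statements at such a point. We let $e_1,\dots,e_n$ be an orthonormal basis of $T_xM$, with corresponding derivatives $\partial_i$.

\begin{lem}\label{lem-bures}
We have
\begin{align}\label{bures}
\sum_{a,b}\frac{|\nabla\Gamma_{ab}|^2}{\gamma_a+\gamma_b}\le2e^{-2Kt}E.
\end{align}
\end{lem}

\begin{proof}
Call the left side $S$. Let $Z_i$ be the constant symmetric matrix with entries $\partial_i\Gamma_{ab}(x,t)/(\gamma_a+\gamma_b)$. Then
$$S=\sum_i\tr(Z_i\,\partial_i\Gamma)=\sum_i\partial_iP_t\langle u,Z_iu\rangle.$$
By (\ref{dom}) and the Cauchy--Schwarz inequality,
\begin{align*}
S&=2\int\sum_{i,a}(Z_iu)_a\,\langle Q_t\nabla u_a,e_i\rangle\,H\,d\mu\\
&\le2\Bigl(\sum_i\int|Z_iu|^2H\,d\mu\Bigr)^{1/2}e^{-Kt}E^{1/2}.
\end{align*}
Since $Z_i$ is symmetric,
$$\sum_i\int|Z_iu|^2H\,d\mu=\sum_{i,a,b}(Z_i)_{ab}^2\,\gamma_b=\frac12\sum_{i,a,b}(Z_i)_{ab}^2(\gamma_a+\gamma_b)=\frac S2.$$
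Thus $S^2\le2Se^{-2Kt}E$, which proves (\ref{bures}).
\end{proof}

The dimension enters only through the following lemma.

\begin{lem}\label{lem-row}
For each $a$,
\begin{align}\label{row}
\sum_b\frac{|\nabla\Gamma_{ab}|^2}{\gamma_b}\le\frac nt\,\gamma_a+4E_a.
\end{align}
\end{lem}

\begin{proof}
Put
$$Y=\partial_t\Gamma_{aa}+\frac n{2t}\gamma_a=\int u_a^2\Bigl(\partial_tH+\frac n{2t}H\Bigr)d\mu.$$
The functions $u_b/\sqrt{\gamma_b}$ are orthonormal for the measure $H(x,\cdot,t)\,d\mu$. Their inner products with $u_a\,\partial_i\log H$, where the derivative is taken in $x$, are $\partial_i\Gamma_{ab}/\sqrt{\gamma_b}$. Bessel's inequality and (\ref{LY}) give
$$\sum_b\frac{|\nabla\Gamma_{ab}|^2}{\gamma_b}\le\int u_a^2\,\frac{|\nabla_xH|^2}{H}\,d\mu\le Y.$$
Next we use $\partial_tH=\Delta_yH$, integrate by parts, and apply (\ref{LY}) in the variable $y$:
$$\partial_t\Gamma_{aa}=-2\int u_a\langle\nabla u_a,\nabla_yH\rangle\,d\mu\le2\sqrt{E_aY}\le2E_a+\frac Y2.$$
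Hence $Y\le2E_a+\frac Y2+\frac n{2t}\gamma_a$, and (\ref{row}) follows.
\end{proof}

We now construct the trace functional. Let $\theta(z)=\Theta(z)=0$ for $z\le1$, and
$$\theta(z)=\Bigl(1-\frac1z\Bigr)^2,\qquad\Theta(z)=z-2\log z-\frac1z\qquad\text{for }z\ge1.$$
Then $\Theta$ is a convex $C^2$ function on $\R$, and $\Theta'=\theta$ increases from $0$ to $1$. For an integer $\ell\ge1$ and a number $\Lambda\ge2$, define
$$\varphi_\Lambda(s)=\sum_{j=0}^{\ell-1}\Lambda^j\,\Theta(s/\Lambda^j),\qquad\sigma_\Lambda(s)=\sum_{j=1}^{\ell-1}\Lambda^{j-1}\,\theta(s/\Lambda^j).$$
The derivative $\varphi_\Lambda'(s)=\sum_j\theta(s/\Lambda^j)$ is a staircase with $\ell$ steps of height one, which begin at $1,\Lambda,\dots,\Lambda^{\ell-1}$.

\begin{lem}\label{lem-stair}
Write $D=D_{\varphi_\Lambda}$. For $s\ge r>0$ the following hold.
\begin{description}
\item[(1)] $\displaystyle D(s,r)\le\frac{\ell}{s+r}$.
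\item[(2)] $\displaystyle D(s,r)\le\frac{1+24/\Lambda}{s+r}+\frac{12\,\sigma_\Lambda(s)}{sr}$.
\item[(3)] $\sigma_\Lambda(s)\le2s/\Lambda$ and $\sigma_\Lambda(s)\le-\partial_\Lambda\varphi_\Lambda(s)$.
\item[(4)] If $z=s/\Lambda^{\ell-1}\ge1$, then $\displaystyle\varphi_\Lambda(s)\ge\ell s\Bigl(1-\frac{1+2\log z}{z}\Bigr)$.
\end{description}
\end{lem}

\begin{proof}
We first show that
\begin{align}\label{onestep}
\theta(z)-\theta(w)\le\frac{z-w}{z+w}\qquad\text{for }z>w>0.
\end{align}
If $w\ge1$, put $v=1/z+1/w$. The left side is then $v(2-v)$ times the right side, and $v(2-v)\le1$. If $w<1<z$, the left side is $\theta(z)-\theta(1)\le\frac{z-1}{z+1}\le\frac{z-w}{z+w}$. If $z\le1$, it is zero.

For (1) and (2) we may assume $s>r$, by continuity. Write $(s+r)D(s,r)=\sum_{j=0}^{\ell-1}x_j$, where
$$x_j=\frac{s+r}{s-r}\bigl(\theta(s/\Lambda^j)-\theta(r/\Lambda^j)\bigr).$$
By (\ref{onestep}) we have $0\le x_j\le1$. This proves (1).

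Numbers $x_j\in[0,1]$ satisfy
\begin{align}\label{bonf}
\sum_jx_j\le1+\sum_{i<j}x_ix_j.
\end{align}
Indeed, both sides are affine in each variable, and at a vertex of the cube the inequality reads $q\le1+\binom q2$ for an integer $q\ge0$. Since $\theta'(z)\le2/z^2$, we have $x_i\le2\Lambda^i(s+r)/(sr)$. Since $\Lambda\ge2$, it follows that
\begin{align}\label{cross}
\sum_{i<j}x_ix_j\le4\,\frac{s+r}{sr}\sum_{j=1}^{\ell-1}\Lambda^{j-1}x_j.
\end{align}
We also note the geometric series bound
\begin{align}\label{geom}
\sum_{j\ge1:\ \Lambda^j<s}\Lambda^{j-1}\le\frac{2s}{\Lambda}.
\end{align}
If $r\le s/2$, then $x_j\le3\theta(s/\Lambda^j)$, and the right side of (\ref{cross}) is at most $12\sigma_\Lambda(s)(s+r)/(sr)$. If $r>s/2$, then $(s+r)/(sr)\le3/s$. As $x_j=0$ unless $\Lambda^j<s$, the right side of (\ref{cross}) is then at most $24/\Lambda$, by (\ref{geom}). In both cases (2) follows from (\ref{bonf}).

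The first inequality in (3) follows from (\ref{geom}). For the second, put $z_j=s/\Lambda^j$. Since $\theta$ is nondecreasing, $\Theta(z)\le(z-1)\theta(z)$. Therefore
$$-\partial_\Lambda\varphi_\Lambda(s)=\sum_{j=1}^{\ell-1}j\Lambda^{j-1}\bigl(z_j\theta(z_j)-\Theta(z_j)\bigr)\ge\sigma_\Lambda(s).$$

Finally, $\Theta(z)/z$ is nondecreasing by convexity. So
$$\frac{\varphi_\Lambda(s)}s=\sum_{j=0}^{\ell-1}\frac{\Theta(z_j)}{z_j}\ge\ell\,\frac{\Theta(z_{\ell-1})}{z_{\ell-1}},$$
which gives (4).
\end{proof}

The function $\varphi_\Lambda$ has slope $\ell$ at infinity. Nevertheless, the leading term of (\ref{fine}) below carries no factor $\ell$.

\begin{prop}\label{prop-key}
For fixed $\Lambda\ge2$, the following inequalities hold on $M\times(0,\infty)$:
\begin{align}
(\Delta-\partial_t)\tr\varphi_\Lambda(\Gamma)&\le2\ell\,e^{-2Kt}E,\label{crude}\\
(\Delta-\partial_t)\tr\varphi_\Lambda(\Gamma)&\le\Bigl(2e^{-2Kt}+\frac{240}\Lambda\Bigr)E+\frac{24n}t\,\tr\sigma_\Lambda(\Gamma).\label{fine}
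\end{align}
\end{prop}

\begin{proof}
We diagonalize $\Gamma$ at the given point. Since $\Gamma$ solves the heat equation, (\ref{hess}) gives
\begin{align}\label{ito}
(\Delta-\partial_t)\tr\varphi_\Lambda(\Gamma)=\sum_{a,b}D(\gamma_a,\gamma_b)\,|\nabla\Gamma_{ab}|^2.
\end{align}
Now (\ref{crude}) follows from Lemma \ref{lem-stair}(1) and Lemma \ref{lem-bures}.

Because $\sigma_\Lambda\ge0$, Lemma \ref{lem-stair}(2) gives, for all $a,b$,
$$D(\gamma_a,\gamma_b)\le\frac{1+24/\Lambda}{\gamma_a+\gamma_b}+12\,\frac{\sigma_\Lambda(\gamma_a)+\sigma_\Lambda(\gamma_b)}{\gamma_a\gamma_b}.$$
By Lemma \ref{lem-bures}, the first term contributes at most $(2e^{-2Kt}+48/\Lambda)E$ to (\ref{ito}). By symmetry, Lemma \ref{lem-row} and Lemma \ref{lem-stair}(3), the second contributes
\begin{align*}
24\sum_a\frac{\sigma_\Lambda(\gamma_a)}{\gamma_a}\sum_b\frac{|\nabla\Gamma_{ab}|^2}{\gamma_b}
&\le\frac{24n}t\sum_a\sigma_\Lambda(\gamma_a)+96\sum_a\frac{\sigma_\Lambda(\gamma_a)}{\gamma_a}E_a\\
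&\le\frac{24n}t\tr\sigma_\Lambda(\Gamma)+\frac{192}\Lambda E.
\end{align*}
Adding the two bounds gives (\ref{fine}).
\end{proof}

\section{Proof of main theorems}\label{sec-4}

Replacing $k$ by $k+\delta/2$ leaves $\ell$ unchanged and at most doubles $A$. Hence
\begin{align}\label{stable}
\Phi(n,k+\delta/2)\le2^{\ell+1}\Phi(n,k).
\end{align}
This allows us to absorb small errors in (\ref{hyp}).

\begin{proof}[Proof of Theorem \ref{main-3}]
We may assume that the $u_a$ have compact support. Indeed, since $M$ is complete, $u_a$ and $\nabla u_a$ can be approximated in $L^2(\nu_T)$ by means of cut-off functions. After orthonormalizing again, (\ref{hyp}) holds with $k+\delta/2$ in place of $k$, and (\ref{stable}) applies.

Write $c=c_T$ and $\mathcal E=\sum_a\int|\nabla u_a|^2d\nu_T$. The hypotheses say that
\begin{align}\label{hyp2}
\Gamma(p,T)=I,\qquad c\,\mathcal E\le(\ell-\delta)m.
\end{align}

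We let $\Lambda$ depend on time so as to cancel the last term of (\ref{fine}). Put
$$\eta=\frac\delta{8\ell^2},\qquad L=\log\frac1\eta,\qquad t_0=\frac{\eta c}2,\qquad t_1=\min\Bigl\{T,\frac{Lc}2\Bigr\}.$$
Since $c\le2T$ and $L>2$, we have $0<t_0<t_1\le T$. We claim that
\begin{align}\label{tails}
\int_0^{t_0}2e^{-2Kt}dt\le\eta c,\qquad\int_{t_1}^T2e^{-2Kt}dt\le\eta c.
\end{align}
The first bound is clear, and so is the second if $t_1=T$. The function $R(t)=\int_t^T2e^{-2Ks}ds$ satisfies $R(t)\le e^{-2Kt}c=-\frac c2R'(t)$ and $R(0)=c$. Thus $R(t)\le ce^{-2t/c}$, which gives the second bound when $t_1=Lc/2$.

Define
$$\Lambda(t)=\frac{120L}\eta+24n\log\frac{t_1}t\qquad\text{for }t_0\le t\le t_1,$$
and extend $\Lambda$ continuously to $[0,T]$ by constants. Since $\log(t_1/t_0)\le\log(L/\eta)\le2L$,
\begin{align}\label{Lam0}
\Lambda_0:=\Lambda(0)\le\Bigl(\frac{120}\eta+48n\Bigr)L.
\end{align}
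Consider
$$\Psi(x,t)=\tr\varphi_{\Lambda(t)}(\Gamma(x,t)),\qquad W(t)=P_{T-t}\bigl(\Psi(\cdot,t)\bigr)(p).$$
By (\ref{moment}), $\tr\Gamma(x,t)\le1$ for all $t\in[0,T]$ once $x$ is far enough from the support of $u$. As $\varphi_\Lambda$ vanishes on $[0,1]$, the function $\Psi$ has compact support in $M\times[0,T]$. Hence $W$ is continuous on $[0,T]$, and for $t\in(0,T)\setminus\{t_0,t_1\}$ we may integrate by parts to obtain
$$-W'(t)=P_{T-t}\bigl((\Delta-\partial_t)\Psi\bigr)(p).$$
Note also that $P_{T-t}(E(\cdot,t))(p)=\mathcal E$.

For $t_0<t<t_1$, the time dependence of $\Lambda$ adds to $(\Delta-\partial_t)\Psi$ the term
$$-\Lambda'(t)\tr(\partial_\Lambda\varphi_\Lambda)(\Gamma)\le-\frac{24n}t\tr\sigma_\Lambda(\Gamma),$$
where we used Lemma \ref{lem-stair}(3). So (\ref{fine}) gives
$$-W'(t)\le\Bigl(2e^{-2Kt}+\frac{2\eta}L\Bigr)\mathcal E\qquad\text{for }t_0<t<t_1.$$
Outside $[t_0,t_1]$, (\ref{crude}) gives $-W'(t)\le2\ell e^{-2Kt}\mathcal E$. We integrate, using (\ref{tails}), $t_1\le Lc/2$ and (\ref{hyp2}):
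\begin{align}\label{upper}
W(0)-W(T)\le(1+\eta+2\ell\eta)\,c\,\mathcal E\le(\ell-\delta+3\ell^2\eta)\,m\le\Bigl(\ell-\frac\delta2\Bigr)m.
\end{align}

It remains to evaluate the two endpoints. Since $\Gamma(p,T)=I$, we have $W(T)=0$. The matrix $\Gamma(x,0)$ has rank at most one and trace $|u(x)|^2$, and $\int|u|^2d\nu_T=m$. By Jensen's inequality,
\begin{align}\label{lower}
W(0)=\int\varphi_{\Lambda_0}(|u|^2)\,d\nu_T\ge\varphi_{\Lambda_0}(m).
\end{align}

Put $z=m/\Lambda_0^{\ell-1}$ and $b=2\ell/\delta$. If $z\ge1$, then (\ref{upper}), (\ref{lower}) and Lemma \ref{lem-stair}(4) give $z\le b(1+2\log z)$. Since $\log z\le\log(4b)+\frac z{4b}-1$, this implies $z\le4b\log(4b)$. The last bound also holds if $z<1$. By (\ref{Lam0}) we conclude that
\begin{align}\label{explicit}
m\le\frac{8\ell}\delta\,\log\frac{8\ell}\delta\,\Bigl[\Bigl(48n+\frac{960\ell^2}\delta\Bigr)\log\frac{8\ell^2}\delta\Bigr]^{\ell-1}.
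\end{align}

If $1/\delta\le n$, the right side of (\ref{explicit}) is at most $C(\ell)\Phi(n,k)$. If $1/\delta>n$, we observe that (\ref{hyp2}) also holds with $(\ell+1,1)$ in place of $(\ell,\delta)$. For that pair (\ref{explicit}) gives $m\le C(\ell)n^\ell$. Since now $A=n$, this is again at most $C(\ell)\Phi(n,k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-1}]
Let $v_1,\dots,v_m\in\mathcal H_k(M)$ be linearly independent, and consider the positive definite matrix
$$G_{ab}(T)=\int v_av_b\,d\nu_T.$$
By the Cheng--Yau estimate \cite{CY75}, the gradients $\nabla v_a$ have polynomial growth. The Gaussian bounds therefore allow us to differentiate and integrate by parts. Since $\Delta(v_av_b)=2\langle\nabla v_a,\nabla v_b\rangle$, we get
$$G_{ab}'(T)=2\int\langle\nabla v_a,\nabla v_b\rangle\,d\nu_T.$$
By (\ref{moment}), $\det G(T)=O(T^{km})$ as $T\to\infty$. Hence there is a $T>0$ with
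$$T\tr\bigl(G(T)^{-1}G'(T)\bigr)=T\frac d{dT}\log\det G(T)\le\Bigl(k+\frac\delta2\Bigr)m.$$
The components of $u=G(T)^{-1/2}v$ are orthonormal in $L^2(\nu_T)$, and the left side above equals $2T\sum_a\int|\nabla u_a|^2d\nu_T$. Theorem \ref{main-3} with $K=0$, together with (\ref{stable}), gives $m\le C(\ell)\Phi(n,k)$. By (\ref{eucl}) this is equivalent to (\ref{main-ineq}).
\end{proof}

We turn to the corollaries. Both use the following consequence of the definition of $\Phi$. If $\ell\ge1$ is an integer and $0<\epsilon\le\ell$, then
\begin{align}\label{eps}
\Phi(n,\ell-\epsilon/\ell)\le\ell\,2^\ell\,\epsilon^{-1}n^{\ell-1}\log^\ell n.
\end{align}

\begin{proof}[Proof of Corollary \ref{cor-shift}]
Let $\epsilon=C_1n^{-1}\log^\ell n$ and $0\le k\le\ell-\epsilon$. Then $\epsilon\le\ell$ and $k\le\ell-\epsilon/\ell$. By Theorem \ref{main-1} and (\ref{eps}), $h_k(M)\le C(\ell)C_1^{-1}n^\ell$. If $C_1=C_1(\ell)$ is large enough, this is at most $n^\ell/\ell!\le h_\ell(\R^n)$.
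\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-eig}]
Let $m=N_X(kK)$, and take the first $m$ eigenfunctions, orthonormal for the normalized volume measure. As $T\to\infty$, the density of $\nu_T$ with respect to that measure tends uniformly to $1$, and $c_T\to1/K$. For large $T$, after orthonormalizing in $L^2(\nu_T)$, we thus obtain (\ref{hyp}) with $k+\delta/2$ in place of $k$. Now (1) follows from Theorem \ref{main-3} and (\ref{stable}).

For (2), write $\lambda_i(X)=(\ell-\epsilon)(n-1)$. Then $\epsilon\le\ell$, and
$$\lambda_i(S^n)-\lambda_i(X)=\ell^2+\epsilon(n-1).$$
If $\epsilon>0$, then (1) and (\ref{eps}) give $i\le C(\ell)\epsilon^{-1}n^{\ell-1}\log^\ell n$. So in all cases $\epsilon(n-1)\le C(\ell)\,i^{-1}n^\ell\log^\ell n$. The term $\ell^2$ obeys a bound of the same form, because $i\le h_\ell(\R^{n+1})\le C(\ell)n^\ell$.
\end{proof}

\section{Remarks on the sharpness}\label{sec-5}

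In this section we prove Theorem \ref{main-2}. The examples are products of Riemannian Schwarzschild metrics in which the sphere is replaced by a complex projective space. These metrics are classical, see Chapter 9 of \cite{Be87}.

Let $s\ge1$ be an integer, put $d=2s$, and let $Y=\mathbb{CP}^s$ carry the Fubini--Study metric with $\Ric_Y=d-1$. Its first positive eigenvalue is $2(d-1)$, with multiplicity $s(s+2)$. Put $F(r)=1-r^{1-d}$. The metric
$$\frac{dr^2}{F(r)}+F(r)\,d\vartheta^2+r^2g_Y,\qquad r\ge1,\quad\vartheta\in\R\Big/\frac{4\pi}{d-1}\mathbb Z,$$
is a smooth complete Ricci-flat metric on $B_s=\R^2\times Y$, a manifold of dimension $2s+2$. The function $r$ is smooth and $1$-Lipschitz on $B_s$.

If $\phi$ is a first eigenfunction of $Y$, then $f(r)\phi$ is harmonic exactly when
$$\bigl((r^d-r)f'\bigr)'=2(d-1)\,r^{d-2}f.$$
This equation has a regular singular point at $r=1$ with both exponents zero. So it has a nonzero solution $f$ which is analytic there, and $f(r)\phi$ is smooth on $B_s$. Infinity is also a regular singular point. Hence $f=O(r^\alpha)$, where $\alpha$ is the positive root of
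$$\alpha(\alpha+d-1)=2(d-1).$$
This relation can be written as $(2-\alpha)(\alpha+d+1)=4$. Therefore
\begin{align}\label{alpha}
\alpha\le2-\frac4{2s+3}\le2-\frac1{s+1}.
\end{align}
Thus $\mathcal H_\alpha(B_s)$ contains $s(s+2)$ independent functions, each with mean zero along $Y$.

\begin{proof}[Proof of Theorem \ref{main-2}]
Since $k\ge1$, we have $\ell\ge2$. If $A<8$ we take $M=\R^n$. Otherwise put
$$s=\lfloor A/4\rfloor-1,\qquad q=\Bigl\lfloor\frac n{4s+4}\Bigr\rfloor,\qquad n'=n-q(2s+2).$$
Then $s\ge A/16$ and $4s+4\le A\le n$. It follows that $q\ge n/(8s+8)$ and $n'\ge n/2$. Also $1/(s+1)\ge1/A\ge\delta$, so $\alpha\le2-\delta$ by (\ref{alpha}).

Let $M=(B_s)^q\times\R^{n'}$. Multiply one of the functions $f(r)\phi$ on one of the $q$ factors $B_s$ by a harmonic polynomial of degree at most $\ell-2$ on $\R^{n'}$. The product is harmonic on $M$, and its growth order is at most $\alpha+\ell-2\le k$. Averaging over the copies of $Y$ shows that the functions coming from different factors are linearly independent. By (\ref{eucl}),
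$$h_k(M)\ge q\,s(s+2)\,h_{\ell-2}(\R^{n'})\ge\frac{An}{128}\cdot\frac{(n/2)^{\ell-2}}{(\ell-2)!}\ge c(\ell)\,A\,h_k(\R^n).\qedhere$$
\end{proof}

\end{document}
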